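\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\MIS}{\textsf{Independent Set}}
\newcommand{\COL}{\textsf{Coloring}}
\newcommand{\SAT}{\textsf{SAT}}

\title{Approximating Independent Set with the Optimal Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast maximum independent set and chromatic number can be
approximated within a factor $r$ on $n$-vertex graphs. For every constant $c<2$
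we give randomized algorithms with the following guarantees:
\begin{enumerate}
\item An $r$-approximation for both problems, for every $r$, in time
$O^*(\exp(O(n/(r\,2^{c\sqrt{\log r}}))))$.
\item In particular, an $n/2^{c\sqrt{\log n}}$-approximation for both problems
in polynomial time.
\end{enumerate}
The first result replaces the polylogarithmic savings of Bansal et al.\ (2017).
The second improves the polynomial-time ratios of Feige (2004) and
Halld\'orsson (1993), and the quasi-polynomial-time ratio
$n/2^{\Omega((\log n)^{1/3})}$ of Lovett (2026).

We also show that the exponent $1/2$ is optimal. For every $\eps>0$, maximum
independent set has no $n/2^{(\log n)^{1/2+\eps}}$-approximation in
quasi-polynomial time, unless NP has randomized quasi-polynomial-time
algorithms. The previous hardness exponent, due to Khot and Ponnuswami (2006),
was $3/4+\eps$.
\end{abstract}

\section{Introduction}

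Neither \MIS{} nor \COL{} has a good polynomial-time approximation, so it is
natural to ask how much time a prescribed ratio $r$ costs. For \MIS, splitting
the vertices into $r$ parts and solving each part exactly takes time
$O^*(2^{n/r})$~\cite{BEP11,CKPW08}. Under the Exponential Time Hypothesis, time
$\exp(n^{1-o(1)}/r^{1+o(1)})$ is necessary~\cite{CLN13}. The remaining question
is how much can be saved in the exponent $n/r$. Bansal, Chalermsook,
Laekhanukit, Nanongkai and Nederlof~\cite{BCLNN} gave an algorithm for \MIS{}
with running time $O^*(\exp(\tilde O(n/(r\log^2 r)+r\log^2 r)))$, where
$\tilde O$ hides powers of $\log\log r$. For \COL{} they saved one factor of
$\log r$.

For $r$ close to $n$, the question becomes that of the best polynomial-time
ratio. The record here is $O(n(\log\log n)^2/\log^3 n)$, due to
Feige~\cite{Feige04} for \MIS{} and to Halld\'orsson~\cite{Hal93} for \COL.
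Recently, Lovett~\cite{Lov26} obtained the ratio $n/2^{\Omega((\log n)^{1/3})}$
for \MIS, deterministically and in time $n^{O((\log n)^{1/3})}$. In the other
direction, Khot and Ponnuswami~\cite{KP06} showed that the ratio
$n/2^{(\log n)^{3/4+\eps}}$ is hard to achieve. In this paper we show that the
correct exponent is $1/2$, and we obtain the corresponding saving for every $r$.

\subsection*{Our Results}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every constant $c<2$ there is a randomized algorithm that, given an
$n$-vertex graph $G$ and $r\ge1$, finds an independent set of size at least
$\alpha(G)/r$ with probability at least $1/2$, in time
\[
O^*\Big(\exp\Big(O\Big(\frac{n}{r\,2^{c\sqrt{\log r}}}\Big)\Big)\Big).
\]
\end{theorem}

The difficult case is that of a graph with an independent set $I$ of density
$1/k$, for a moderate value of $k$. We maintain a weighting of the vertices and
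try to increase the weight of the unknown set $I$. In each round we find a
solution of minimum entrywise $\ell_q$ norm to a semidefinite relaxation. If the
norm is small, the solution yields a distribution on the vertices that spans
few edges, and hence a large independent set. If the norm is large, then
first-order optimality shows that a power of a random row has a fair chance of
being a better weighting.

The closest earlier work is that of Lovett~\cite{Lov26}. He obtains a density
increment from the nonnegativity of entrywise powers of a covariance matrix, an
idea that comes from Kelley and Meka~\cite{KM23} (see also~\cite{KLM24}). Our
Claim~\ref{cl:round} rests on the same idea. There are two new ingredients.
First, we measure progress by an $\ell_q$ norm instead of a threshold on the
marginals. This removes a factor $\log k$ from the exponent of the loss, and it
allows many small increments, which is what we need when $r$ is far from $n$.
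Second, we replace the Lasserre hierarchy by a sequence of polynomial-size
programs. Norm minimization has been used before to force correlation with a
hidden solution, in list-decodable learning~\cite{KKK19,RY20}.

The same running time is possible for \COL.

\begin{theorem}\label{thm:col}
For every constant $c<2$ there is a randomized algorithm that, with probability
at least $1/2$, properly colors $G$ with at most $r\chi(G)$ colors, within the
time bound of Theorem~\ref{thm:main}.
\end{theorem}

For $r=n/2^{c\sqrt{\log n}}$ we have $\sqrt{\log r}=\sqrt{\log n}-O(1)$, so
both running times are polynomial.

\begin{corollary}\label{cor:poly}
For every constant $c<2$, \MIS{} and \COL{} have randomized polynomial-time
$n/2^{c\sqrt{\log n}}$-approximation algorithms.
\end{corollary}

The method also applies to graphs with a linear-size independent set.

\begin{theorem}\label{thm:k}
There is a constant $c_0>0$ such that, given $k\ge2$ and a graph with
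$\alpha(G)\ge n/k$, a randomized algorithm finds an independent set of size
$\Omega(n^{c_0/\log k})$ in time $k^{O(\log k)}\poly(n)$.
\end{theorem}

Removing such sets repeatedly colors a $k$-colorable graph with
$n^{1-\Omega(1/\log k)}$ colors, for fixed $k$ and large $n$. The classical
semidefinite algorithms for these two problems~\cite{AK98,KMS98} have
$\Theta(1/k)$ in place of $\Omega(1/\log k)$.

\paragraph{Connections to PCP parameters.}
Our last result is a matching lower bound.

\begin{theorem}\label{thm:hard}
Let $\eps>0$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{(\log n)^{O(1)}})$,
no randomized quasi-polynomial-time algorithm approximates \MIS{} within
$n/2^{(\log n)^{1/2+\eps}}$.
\end{theorem}

Under this assumption, $\sqrt{\log r}$ cannot be replaced by
$(\log r)^{1/2+\eps}$ in Theorem~\ref{thm:main}, since that would give a
polynomial-time $n/2^{(\log n)^{1/2+\eps/2}}$-approximation. The lower bound
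applies to running times that hold for all $r$. It does not show optimality for
each fixed $r$ separately.

The proof requires a PCP with a very small amortized free-bit complexity and a
short proof. Khot~\cite{Khot01} combined Hadamard codes with the graph test of
Samorodnitsky and Trevisan~\cite{ST00}, and obtained soundness $2^{-t^2}$ from
$O(t)$ free bits. The bound of~\cite{KP06} uses this verifier. Hypergraph tests
do better~\cite{ST09}, but they rely on long codes, which are too large here.
We run a $j$-uniform hypergraph test on Hadamard codes of \emph{tensor products}
of labels, and obtain soundness about $2^{-t^j}$ from $jt$ free bits with proof
length $2^{t^{j+2}}$. The analysis removes one tensor factor at a time and needs
no inverse theorem for Gowers norms. The layered structure is related to
multilayered PCPs~\cite{DGKR05}, and the induction is inspired by Peluse's
degree lowering~\cite{Pel19}.

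\paragraph{Further related results.}
Hardness of approximating \MIS{} within $n^{1-\eps}$ is due to
H{\aa}stad~\cite{Has99}. Feige~\cite{Feige97} showed that the Lov\'asz theta
function can exceed $\alpha(G)$ by a factor $n/2^{O(\sqrt{\log n})}$, a ratio of
the same form as in Corollary~\ref{cor:poly}. The paper~\cite{BCLNN} also treats
vertex cover, which we do not consider.

\section{Preliminaries}

We write $\alpha(G)$ and $\chi(G)$ for the independence number and the chromatic
number of $G=(V,E)$, and $n=|V|$. Logarithms are to base two, $\exp(x)=2^x$,
and $O^*$ hides factors polynomial in $n$. Hidden constants, including the
degrees of these polynomials, may depend on the constants $c$, $\delta$ and $j$
below. Success probabilities can be raised to $1-2^{-n}$ by repetition.

Norms are taken with respect to uniform measures:
$\|g\|_q^q=\E_v|g(v)|^q$ for $g:V\to\mathbb R$, and
$\|X\|_q^q=\E_{u,v}|X_{uv}|^q$ for a matrix $X$. Row $u$ of $X$ is denoted by
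$X_u$. By the Schur product theorem, entrywise integer powers of a positive
semidefinite matrix are positive semidefinite. We use two more standard facts.

\begin{lemma}[Motzkin and Straus~\cite{MS65}]\label{lem:ms}
Given a distribution $\nu$ on $V$, one can find in polynomial time an
independent set of size at least $1/\Pr_{u,v\sim\nu}[u=v\text{ or }uv\in E]$.
\end{lemma}
\begin{proof}
Suppose the support contains an edge. The probability in the statement is an
affine function of the mass shifted from one endpoint to the other, so we can
empty one endpoint without increasing it. Repeat until the support $S$ is
independent. The probability is then at least $1/|S|$.
\end{proof}

\begin{lemma}[Box inequality~\cite{BNS92}]\label{lem:box}
Let $x_1,\dots,x_j$ be independent random variables with independent copies
$x'_1,\dots,x'_j$. Let $\Phi,g_1,\dots,g_j$ be $\pm1$-valued functions of
$(x_1,\dots,x_j)$, where $g_i$ does not depend on $x_i$. Then
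\[
\big|\E\,\Phi g_1\cdots g_j\big|^{2^j}\le\E\prod_{\sigma\subseteq[j]}\Phi(x^\sigma),
\]
where $x^\sigma$ has $x'_i$ in the positions $i\in\sigma$ and $x_i$ elsewhere.
\end{lemma}

\section{Faster Approximation via Norm Minimization and Reweighting}

\subsection{Maximum Independent Set}

Theorems~\ref{thm:main} and~\ref{thm:k} both follow from the next lemma.

\begin{lemma}\label{lem:key}
Fix $\delta\in(0,1)$. Let $k,M\ge1$, and let $q\ge6/\delta$ be an integer with
$2M(4k)^q\le n$. Given a graph with $\alpha(G)\ge n/k$, a randomized algorithm
finds an independent set of size at least $M$, with probability at least $1/2$,
in time
\[
O^*\Big(\exp\Big(O\big(\log^2(4k)\,(1+M2^{-(1-\delta)q})\big)\Big)\Big).
\]
\end{lemma}

\begin{proof}
A \emph{weight} is a function $y:V\to\mathbb R_{\ge0}$ with
$\|y\|_{q/(q-1)}\le1$. For $g\ge0$ put $g^\#=(g/\|g\|_q)^{q-1}$, with $0^\#=0$.
This is a weight. For a weight $y$, let $\mathcal K(y)$ be the set of symmetric
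matrices $X$ such that
\[
X\succeq0,\qquad 0\le X_{uv}\le16k^2,\qquad X_{uv}=0\ \text{ for }uv\in E,\qquad
\E_{u,v}\,y(u)X_{uv}y(v)\ge1 .
\]
Set
\[
\gamma=\big(1+2^{q-3}/M\big)^{1/(3q)},\qquad T=\lceil\log(4k)/\log\gamma\rceil .
\]
The algorithm is given in Figure~\ref{fig:alg}. We first analyze it in exact
arithmetic, and discuss precision at the end.

\begin{figure}[ht]
\begin{framed}
Start with $y\equiv1$, and repeat the following $T$ times.
\begin{enumerate}
\item Find $X\in\mathcal K(y)$ that minimizes $\|X\|_q^q$. Stop if none is found.
\item Apply Lemma~\ref{lem:ms} with $\nu(u)$ proportional to
$(\E_vX_{uv}y(v))^q$. If the independent set has size at least $M$, return it.
\item Let $\rho(u)=\|X_u\|_q$. With probability $1/2$, set $y\gets\rho^\#$.
Otherwise draw $u$ with probability proportional to $\rho^\#(u)$, and set
$y\gets X_u^\#$.
\end{enumerate}
\end{framed}
\caption{One trial of the algorithm for Lemma~\ref{lem:key}.}\label{fig:alg}
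\end{figure}

\begin{claim}\label{cl:round}
Let $X\in\mathcal K(y)$. If Step~2 does not return, then $\|X\|_q\ge\gamma^3$.
\end{claim}
\begin{proof}
Let $Z=\E_{u,v}\,y(u)X_{uv}y(v)\ge1$ and $\mu(u)=Z^{-1/2}\,\E_vX_{uv}y(v)\ge0$.
The Cauchy--Schwarz inequality for the form $X$ shows that
$C=X-\mu\mu^{\mathsf T}$ is positive semidefinite. In particular
$\mu(u)^2\le X_{uu}\le16k^2$. H\"older's inequality gives
$\|\mu\|_q\ge\E_u\,\mu(u)y(u)=Z^{1/2}\ge1$. Hence
\[
\nu(u)=\frac{\mu(u)^q}{n\|\mu\|_q^q}\le\frac{(4k)^q}{n}\le\frac1{2M}.
\]
Thus $\Pr_{u,v\sim\nu}[u=v]\le1/(2M)$. Since Step~2 does not return,
Lemma~\ref{lem:ms} implies that $p:=\Pr_{u,v\sim\nu}[uv\in E]\ge1/(2M)$. Now expand
\[
\|X\|_q^q=\sum_{i=0}^q\binom qi\,\E_{u,v}\big[\mu(u)^{q-i}\,C_{uv}^{\,i}\,\mu(v)^{q-i}\big].
\]
Every expectation is nonnegative by the Schur product theorem, and the one for
$i=0$ equals $\|\mu\|_q^{2q}$. For even $i\ge2$ the integrand is nonnegative.
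On an edge it equals $\mu(u)^q\mu(v)^q$, because $C_{uv}=-\mu(u)\mu(v)$ there.
So each of these expectations is at least $p\|\mu\|_q^{2q}$, and
\[
\|X\|_q^q\ge1+(2^{q-1}-1)p\ge1+2^{q-3}/M=\gamma^{3q}.\qedhere
\]
\end{proof}

Fix an independent set $I$ of size at least $n/k$. The \emph{score} of a weight
$y$ is $\beta(y)=\E_v\,y(v)\one_I(v)$. We have $\beta(y)\le\|y\|_1\le1$, and the
initial score is at least $1/k$.

\begin{claim}\label{cl:opt}
If $\beta(y)\ge1/(2k)$, then $\mathcal K(y)$ is nonempty, and the minimizer $X$
satisfies
\[
\E_u\big[\rho^\#(u)\,\one_I(u)\,\beta(X_u^\#)\big]\ge\|X\|_q\,\beta(y)^2 .
\]
\end{claim}
\begin{proof}
The matrix $X^*=\one_I\one_I^{\mathsf T}/\beta(y)^2$ belongs to the convex set
$\mathcal K(y)$. The derivative of the objective at $X$ in the direction
$X^*-X$ is therefore nonnegative. This says that
\[
\E_{u,v}\,X_{uv}^{q-1}\,\one_I(u)\one_I(v)\ge\beta(y)^2\,\|X\|_q^q .
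\]
Since $\|\rho\|_q=\|X\|_q$, we have
$\rho^\#(u)X_u^\#(v)=X_{uv}^{q-1}/\|X\|_q^{q-1}$. Dividing by $\|X\|_q^{q-1}$
proves the claim.
\end{proof}

Consider a round that starts with $\beta(y)\ge1/(2k)$ and does not return. The
two claims give, with a factor $\gamma$ to spare,
\begin{equation}\label{eq:step}
\E_u\big[\rho^\#(u)\,\one_I(u)\,\beta(X_u^\#)\big]\ge\gamma^2\beta(y)^2 .
\end{equation}
We compare the algorithm with a \emph{guided} process, in which Step~3 draws $u$
with probability proportional to $\rho^\#(u)\one_I(u)$. Let $b_0=\beta(\rho^\#)$,
and let $b_1$ be the expectation of $\beta(X_u^\#)$ under the guided draw. The
left side of~\eqref{eq:step} equals $b_0b_1$. This has two consequences.
\begin{itemize}
\item[(a)] In the guided process, the expected next score is
$(b_0+b_1)/2\ge\sqrt{b_0b_1}\ge\gamma\beta(y)$.
\item[(b)] As $b_1\le1$, we have $b_0\ge1/(4k^2)$. The algorithm draws each
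$u\in I$ with $b_0/\|\rho^\#\|_1\ge1/(4k^2)$ times its guided probability.
\end{itemize}
Let $y_0,y_1,\dots$ be the weights in the guided process. Let $\tau$ be the first
index $i$ such that $i=T$, or $\beta(y_i)<1/(2k)$, or the round with weight $y_i$
returns. Call the process \emph{successful} if $\tau<T$ and
$\beta(y_\tau)\ge1/(2k)$; in this case it returns. By (a),
$\gamma^{-i}\beta(y_i)$ is a submartingale up to time $\tau$. Therefore
\[
\frac1k\le\E\big[\gamma^{-\tau}\beta(y_\tau)\big]
\le\Pr[\text{success}]+\frac1{2k}+\gamma^{-T}.
\]
Since $\gamma^T\ge4k$, the guided process succeeds with probability at least
$1/(4k)$. Applying (b) along each successful path shows that a trial of the
algorithm returns with probability at least $(4k^2)^{-T}/(4k)$. Hence
$(4k)^{O(T)}$ trials suffice.

To bound $T$, let $\lambda=\max\{1,M2^{-(1-\delta)q}\}$. By concavity of the
logarithm,
\[
3q\log\gamma\ge\log\big(1+2^{\delta q-3}/\lambda\big)
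\ge\frac{\delta q-3}{\lambda}\ge\frac{\delta q}{2\lambda}.
\]
Thus $T=O(\lambda\log(4k))$, which gives the stated running time.

It remains to show that a round can be carried out in polynomial time. If
$\beta(y)\ge1/(2k)$, then $\mathcal K(y)$ contains $X^*+Y$ for every symmetric
$Y$ that vanishes on edges, has diagonal entries in $[1,2]$, and has all other
entries in $[0,1/n]$. So it contains a ball of radius $1/\poly(n)$ in the space
of symmetric matrices vanishing on edges. For any $\xi=n^{-O(1)}$, the ellipsoid
method~\cite{GLS88} then finds in polynomial time a rational
$X\in\mathcal K(y)$ whose objective is within $\xi$ of the minimum. (We cut the
solver off after this time.) Claim~\ref{cl:round} holds for this $X$ as stated.

Because $(4k)^q\le n$, the second derivative of the objective on the segment
from $X$ to $X^*$ is at most $q^2n^2$. Moving a $\sqrt\xi$ fraction of the way
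along it shows that the directional derivative in Claim~\ref{cl:opt} is at least
$-\sqrt\xi(1+q^2n^2)$. We also round the new weights down to rationals, with
error at most $\xi$ per entry; they remain weights. Since $\gamma-1$ and
$\beta(y)^2$ are at least $1/\poly(n)$, the spare factor $\gamma$ absorbs both
errors for a suitable $\xi$. Thus \eqref{eq:step} remains valid, and so does the
rest of the analysis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\delta\in(0,1)$ with $2(1-\delta)>c$, and put $s=\sqrt{\log r}$. We may
assume that $r$ exceeds a large constant, since otherwise exhaustive search is
fast enough. We try all $n$ possible values of $\alpha(G)$, running each
attempt for the time allowed below, and keep the largest independent set found.
For the correct value let $k=n/\alpha(G)$ and $M=n/(kr)$. If $M\le1$, a single
vertex suffices. So assume $M>1$, and in particular $r<n$.

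Suppose first that $k>2^{2s}$. A random set of $\lceil M\rceil$ vertices lies in
a fixed maximum independent set with probability at least $(2k)^{-M-1}$. Repeated
sampling succeeds in time
\[
O^*\Big(\exp\Big(\frac nr\cdot\frac{\log(2k)}k\Big)\Big)
\le O^*\Big(\exp\Big(\frac nr\cdot\frac{2s+1}{2^{2s}}\Big)\Big).
\]

Now suppose that $k\le2^{2s}$. Let $\kappa=\log(4k)\le2s+2$ and
$q=\lfloor(s^2-1)/\kappa\rfloor$. Then $2(4k)^q\le r$ and
$q\ge s^2/\kappa-2\ge6/\delta$, so Lemma~\ref{lem:key} applies. Moreover,
\[
\log k+(1-\delta)q\ge(1-\delta)\Big(\kappa+\frac{s^2}\kappa\Big)-4\ge2(1-\delta)s-4 .
\]
The exponent in the running time is therefore
$O(s^2)+O(s^2\,2^{-2(1-\delta)s}\,n/r)$. The first term contributes a factor
$r^{O(1)}\le\poly(n)$, and the second is $O(2^{-cs}n/r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
Let $q=\lfloor\log(n/2)/\log(8k)\rfloor$. If $q<12$, then $n\le k^{O(1)}$ and a
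single vertex suffices. Otherwise apply Lemma~\ref{lem:key} with $\delta=1/2$ and
$M=2^{q/2}$.
\end{proof}

\subsection{Graph Coloring}

We use the reduction of~\cite{BCLNN}, with a smaller remainder.

\begin{proof}[Proof of Theorem~\ref{thm:col}]
An optimal coloring can be found in time $O^*(2^n)$~\cite{BHK09}, so we may
assume that $r$ is large. Fix $c'\in(c,2)$ and let $r'=r/(4\log r)$. While more
than $n/r^2$ vertices remain, find an $r'$-approximate independent set in the
remaining graph, give it a new color, and remove it. For this we use
Theorem~\ref{thm:main} with constant $c'$ and amplified success probability.
Then color the remaining vertices optimally with new colors.

Each iteration removes at least a $1/(r'\chi(G))$ fraction of the remaining
vertices. So there are at most $2r'\chi(G)\ln r+1$ iterations, and the number of
colors is at most $(r/2)\chi(G)+1+\chi(G)\le r\chi(G)$. For large $r$, both
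$r'2^{c'\sqrt{\log r'}}$ and $r^2$ exceed $r2^{c\sqrt{\log r}}$. This gives the
running time.
\end{proof}

\section{PCP Parameters and Hardness of Approximation}

Theorem~\ref{thm:hard} follows from the PCP below. We state it with a single
accepting configuration, so that the free bits appear in the completeness.

\begin{theorem}\label{thm:pcp}
Fix an integer $j\ge2$. There is a randomized polynomial-time reduction from a
formula $\varphi$ to a nonadaptive polynomial-time verifier and an integer
$t=(\log|\varphi|)^{O(1)}$, larger than any prescribed constant, such that with
high probability:
\begin{itemize}
\item The proof has at most $2^{t^{j+2}}$ bits. For each random string, the
acceptance condition is a conjunction of literals in these bits.
\item If $\varphi$ is satisfiable, some proof is accepted with probability at
least $2^{-jt-1}$.
\item Otherwise, every proof is accepted with probability at most $2^{1-t^j}$.
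\end{itemize}
\end{theorem}

We prove Theorem~\ref{thm:pcp} in four steps, and then pass to \MIS.

\subsection{Proof of Theorem~\ref{thm:hard}}

\paragraph{Step 1: A game with affine constraints.}
We start from the following result of Harsha, Khot, Lee and Thiruvenkatachari.

\begin{theorem}[\cite{HKLT19}]\label{thm:lin}
For every constant $C$ there is a randomized polynomial-time reduction from
\SAT{} to systems of linear equations over $\F_2$, with $N$ variables and three
variables per equation, such that the following holds with high probability. If
the formula is satisfiable, some assignment satisfies a $1-(\log N)^{-C}$
fraction of the equations. Otherwise, no assignment satisfies more than a
$1/2+(\log N)^{-C}$ fraction.
\end{theorem}

We may assume that $N$ is large in terms of $j$, since small systems can be
solved directly. Consider the usual two-prover game. Bob receives a random
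equation and answers with one of its four solutions. Alice receives a random
variable of that equation and answers with a bit. They win if they agree. In the
unsatisfiable case the value of this game is at most $11/12$.

Let $\mathcal G$ be its $d$-fold parallel repetition, where
$d=\lceil\log^2N\rceil$. Denote the questions of Alice and Bob by $p$ and $w$.
Parametrize the solutions of each equation affinely by $\F_2^2$. The answers are
then labels $z(p)\in\F_2^d$ and $z(w)\in\F_2^{2d}$, and the provers win if
$z(p)=\pi_{pw}(z(w))$, where $\pi_{pw}$ is an affine map. In the satisfiable
case, some labeling wins with probability at least $1-d(\log N)^{-C}$. By the
parallel repetition theorem~\cite{Raz98}, a game with constant answer size and
value at most $11/12$ has $u$-fold value $2^{-\Omega(u)}$. So in the
unsatisfiable case, for every $i\ge1$,
\begin{equation}\label{eq:raz}
\text{the provers win $i$ parallel copies of $\mathcal G$ with probability at most $N^{-i}$.}
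\end{equation}
Set
\[
L=(2d+1)^j,\qquad\Lambda=2L,\qquad t=\Lambda^j,\qquad m=t^{j+1}.
\]
These are polylogarithmic in $N$, so $8m\le N$ and $m\le2^{L-1}$. We choose
$C=C(j)$ so that $mjd(\log N)^{-C}\le1/2$.

\paragraph{Step 2: The verifier.}
For $0\le\ell\le j$, let $U_\ell$ be the vector space of functions
$(\F_2^{2d})^\ell\to\F_2$ that are affine in each of their $\ell$ arguments.
Thus $U_0=\F_2$. For $\ell\ge1$ define $V_\ell$ in the same way, but with the
last argument in $\F_2^d$. All these spaces have dimension at most $L$. We regard
$U_{\ell-1}$ as a subspace of both $V_\ell$ and $U_\ell$, consisting of the
functions that ignore the last argument.

Given a question pair $(p_\ell,w_\ell)$, composing with $\pi_{p_\ell w_\ell}$ in
the last argument is a linear map $V_\ell\to U_\ell$ that is the identity on
$U_{\ell-1}$. So $j$ question pairs give a chain of linear maps
\begin{equation}\label{eq:chain}
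U_0\subseteq V_1\to U_1\subseteq V_2\to U_2\subseteq\cdots\subseteq V_j .
\end{equation}
To add elements of different spaces, we move them along the chain to the last
space involved.

A \emph{symbol of level} $\ell\in[j]$ is a tuple $(w_1,\dots,w_{\ell-1},p_\ell,f)$
with $f\in V_\ell$. A symbol of level $0$ is an element $f\in U_0$. A proof is a
function $F$ from $m$-tuples of symbols to $\{\pm1\}$. We require $F$ to be
\emph{folded}: adding the constant $1$ to the function $f$ of any one symbol
changes the sign of $F$. This is enforced by storing only the entries in which
all the functions vanish at the origin. A symbol has $O(L)$ bits, so the proof
has $2^{O(mL)}\le2^{t^{j+2}}$ bits.

The verifier is given in Figure~\ref{fig:ver}. We call the $m$ coordinates of a
query \emph{blocks}.

\begin{figure}[ht]
\begin{framed}
\begin{enumerate}
\item Independently in each block, draw $j$ independent question pairs
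$(p_1,w_1),\dots,(p_j,w_j)$ of $\mathcal G$.
\item Independently in each block and for each $(i,a)\in[j]\times[t]$, let
$f_{i,a}$ be \emph{blank} with probability $1/2$, and uniform in $V_i$ otherwise.
\item For $\mathbf a=(a_1,\dots,a_j)\in[t]^j$, form the query $Q_{\mathbf a}$
block by block. Let $\ell$ be the largest $i$ for which $f_{i,a_i}$ is not blank.
Use the symbol
\[
\Big(w_1,\dots,w_{\ell-1},\,p_\ell,\ \sum_{i\le\ell}f_{i,a_i}\Big),
\]
where blanks count as zero. If all are blank, use the symbol $0$ of level $0$.
\item Accept if $F(Q_{\mathbf a})=1$ for every $\mathbf a\in[t]^j$.
\end{enumerate}
\end{framed}
\caption{The verifier for Theorem~\ref{thm:pcp}.}\label{fig:ver}
\end{figure}

For completeness, take a good labeling $z$. Let the \emph{value} of a symbol be
$f(z(w_1),\dots,z(w_{\ell-1}),z(p_\ell))$, or $f$ itself at level $0$. Let $F$ be
$-1$ raised to the sum of the $m$ values. This proof is folded. With probability
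at least $1/2$, the labeling wins on all $mj$ question pairs. Fix such questions.
The maps in~\eqref{eq:chain} then preserve values, so
\[
F(Q_{\mathbf a})=(-1)^{g_{1,a_1}+\dots+g_{j,a_j}},
\]
where $g_{i,a}$ is the sum over all blocks of the value of $f_{i,a}$. The $jt$
bits $g_{i,a}$ are independent, and each is zero with probability at least $1/2$.
Hence the verifier accepts with probability at least $2^{-jt-1}$.

\paragraph{Step 3: Removing one level at a time.}
From now on assume~\eqref{eq:raz}. Consider $m'$ blocks, where $1\le m'\le m$,
and write $\bU_i=U_i^{m'}$ and $\bV_i=V_i^{m'}$. Let $(\bp_i,\bw_i)$ consist of
$m'$ independent question pairs, and let $h_i$ be uniform in $\bV_i$, all
independently for $i\in[j]$. Put $h_\sigma=\sum_{i\in\sigma}h_i$, with
$h_\emptyset=0$.

For $1\le\ell<j$, let $E_\ell$ be the maximum of
\begin{equation}\label{eq:E}
\bigg|\E\Big[\prod_{\emptyset\ne\sigma\subseteq[\ell]}A_\sigma(h_\sigma)
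\prod_{\sigma\subseteq[\ell]}B_\sigma(y+h_\sigma)\Big]\bigg|,
\end{equation}
where $y$ is independent and uniform in $\bU_\ell$. The maximum is over all
families of functions of the following kind:
\begin{itemize}
\item $A_\sigma:\bV_i\to\{\pm1\}$, where $i=\max\sigma$, may depend on
$\bw_1,\dots,\bw_{i-1}$ and $\bp_i$;
\item $B_\sigma:\bU_\ell\to\{\pm1\}$ may depend on $\bw_1,\dots,\bw_\ell$;
\item $A_{\{1\}}$ is folded in each of the $m'$ blocks.
\end{itemize}

\begin{lemma}\label{lem:lower}
$E_\ell\le\ell\cdot2^{-m'/\Lambda^{\ell-1}}$.
\end{lemma}
\begin{proof}
We use induction on $\ell$. Let $s=m'/\Lambda^{\ell-1}$ and
$\theta=\lceil s\rceil$. Condition on the \emph{lower data}, by which we mean
$(\bp_i,\bw_i,h_i)$ for all $i<\ell$. This fixes the product $\Pi$ of the factors
$A_\sigma(h_\sigma)$ with $\max\sigma<\ell$. With $\sigma$ ranging over the
subsets of $[\ell-1]$, define
\[
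A(x)=\prod_\sigma A_{\sigma\cup\{\ell\}}(x+h_\sigma),\quad
B(y)=\prod_\sigma B_\sigma(y+h_\sigma),\quad
B'(y)=\prod_\sigma B_{\sigma\cup\{\ell\}}(y+h_\sigma).
\]
Here each $h_\sigma$ is an element of $\bU_{\ell-1}$ determined by the lower
data. So, given the lower data, $A$ depends only on $\bp_\ell$, while $B$ and
$B'$ depend only on $\bw_\ell$.

For a linear functional $\psi$ on $\bU_\ell$, let $\psi_V$ be its pullback to
$\bV_\ell$ and let $\psi_U$ be its restriction to $\bU_{\ell-1}$. Writing $x$ for
$h_\ell$ and expanding in the characters $(-1)^{\psi(\cdot)}$, we see that the
expectation in~\eqref{eq:E} is the expectation of
\begin{equation}\label{eq:fourier}
\Pi\cdot\E_{x,y}\big[A(x)B(y)B'(x+y)\big]
=\Pi\sum_\psi\widehat A(\psi_V)\widehat B(\psi)\widehat{B'}(\psi).
\end{equation}
Call $\psi$ \emph{heavy} if $\psi_U$ is nonzero on at least $\theta$ blocks, and
\emph{light} otherwise.

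\smallskip\noindent\emph{Heavy terms.}
Keep the lower data fixed. By Cauchy--Schwarz and Parseval, the heavy terms
contribute at most $\sqrt\eta$ in absolute value, where
\[
\eta=\E_{\bp_\ell,\bw_\ell}\sum_{\psi\text{ heavy}}\widehat A(\psi_V)^2\,\widehat B(\psi)^2 .
\]
Let Alice, who knows $\bp_\ell$, draw a functional $\psi'$ with probability
$\widehat A(\psi')^2$. Let Bob, who knows $\bw_\ell$, draw $\psi$ with
probability $\widehat B(\psi)^2$. For a set $J$ of $\theta$ blocks, let $\eta_J$
be the probability that $\psi'=\psi_V$ and that $\psi_U$ is nonzero on every
block of $J$. Then $\eta\le\sum_J\eta_J$.

We turn this into a strategy for $\theta$ copies of $\mathcal G$. The provers
place their questions in the blocks of $J$ and draw the other question pairs
with shared randomness. For each $b\in J$ they also share a uniform
$g_b\in U_{\ell-1}$. If $f$ is an affine function of the $\ell$-th argument, then
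the product $g_bf$ is affine in each argument. Bob considers the linear
functional $f\mapsto\psi_b(g_bf)$ on the affine functions on $\F_2^{2d}$, where
$\psi_b$ is the component of $\psi$ in block $b$. If $\psi_b(g_b)=1$, this
functional maps the constant $1$ to $1$. It is then evaluation at a unique point
$z_b\in\F_2^{2d}$, and Bob answers $z_b$. Alice obtains $z'_b\in\F_2^d$ from
$\psi'_b$ in the same way.

On the event defining $\eta_J$, we have $\psi_b(g_b)=1$ for all $b\in J$ with
probability $2^{-\theta}$. When this happens, also $\psi'_b(g_b)=1$. Moreover, if
$\pi$ is the projection in block $b$, then for every affine $f$ on $\F_2^d$,
\[
f(z'_b)=\psi'_b(g_bf)=\psi_b\big(g_b\cdot(f\circ\pi)\big)=f(\pi(z_b)).
\]
So $z'_b=\pi(z_b)$, and the provers win all $\theta$ copies. By~\eqref{eq:raz},
$\eta_J\le(2/N)^\theta$. Hence $\eta\le(2m/N)^\theta\le4^{-\theta}$, and the
heavy terms contribute at most $2^{-s}$.

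\smallskip\noindent\emph{Light terms.}
If $\ell=1$, then $\theta=m'$ and $A=A_{\{1\}}$ is folded. So
$\widehat A(\psi_V)=0$ unless $\psi_U$ is nonzero on every block. The light terms
vanish, which proves the base case.

Let $\ell\ge2$, and fix a functional $\phi$ on $\bU_{\ell-1}$. With $v$ uniform
in $\bU_{\ell-1}$, Fourier expansion gives
\[
\sum_{\psi:\ \psi_U=\phi}\widehat A(\psi_V)\widehat B(\psi)\widehat{B'}(\psi)
=\E_{x,y,v}\big[(-1)^{\phi(v)}A(x+v)B(y+v)B'(x+y+v)\big].
\]
Multiply by $\Pi$. Now fix $\bp_\ell,\bw_\ell,x,y$, which are independent of the
lower data, and average over $v$ and the lower data. For
$\sigma\subseteq[\ell-1]$, define a function on $\bU_{\ell-1}$ by
\[
\widetilde B_\sigma(v)=A_{\sigma\cup\{\ell\}}(x+v)\,B_\sigma(y+v)\,B_{\sigma\cup\{\ell\}}(x+y+v).
\]
It depends only on $\bw_1,\dots,\bw_{\ell-1}$. The average is
\[
\E\Big[\Pi\cdot(-1)^{\phi(v)}\prod_{\sigma\subseteq[\ell-1]}\widetilde B_\sigma(v+h_\sigma)\Big].
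\]
After absorbing $(-1)^{\phi(v)}$ into $\widetilde B_\emptyset$, this has the
form~\eqref{eq:E} at level $\ell-1$. Its absolute value is therefore at most
$E_{\ell-1}\le(\ell-1)2^{-\Lambda s}$.

At most $(m2^L)^{\theta-1}\le2^{(\Lambda-1)s}$ functionals $\phi$ are nonzero on
fewer than $\theta$ blocks. So the light terms contribute at most
$(\ell-1)2^{-s}$, and $E_\ell\le\ell\,2^{-s}$.
\end{proof}

\paragraph{Step 4: Soundness.}
The acceptance probability is $\E\prod_{\mathbf a}(1+F(Q_{\mathbf a}))/2$. After
expanding the product, it suffices to show that
\begin{equation}\label{eq:bias}
\Big|\E\prod_{\mathbf a\in S}F(Q_{\mathbf a})\Big|\le2^{-t^j}
\qquad\text{for every nonempty }S\subseteq[t]^j .
\end{equation}
Choose $\mathbf a\in S$, and let $x_i$ be the tuple of the entries $f_{i,a_i}$ in
all $m$ blocks. Fix the questions and all the other entries. Write
$F(Q_{\mathbf a})=\Phi(x_1,\dots,x_j)$. Every other factor in~\eqref{eq:bias} is
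independent of at least one $x_i$. By Lemma~\ref{lem:box} and Jensen's
inequality, the $2^j$-th power of the left side of~\eqref{eq:bias} is at most
\[
\Gamma=\E\prod_{\sigma\subseteq[j]}\Phi(x^\sigma),
\]
where the expectation now includes the questions.

Call a block \emph{good} if, for every $i$, its entry in $x_i$ is blank and its
entry in $x'_i$ is not. Blocks are good independently with probability $4^{-j}$.
By the Chernoff bound, the number $m'$ of good blocks is at least
$m/(2\cdot4^j)$, except with probability $2^{-\Omega(m)}$. Condition on a set of
good blocks of at least this size, and on all the data in the other blocks. The
questions in the good blocks remain independent. The entries of $x'_i$ in these
blocks form a uniform element $h_i\in\bV_i$.

The factor $\Phi(x^\emptyset)$ is now a constant. For $\sigma\ne\emptyset$ and
$i=\max\sigma$, the query defining $\Phi(x^\sigma)$ has a symbol of level $i$ in
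every good block, and the functions in these symbols form $h_\sigma$. So
$\Phi(x^\sigma)=A_\sigma(h_\sigma)$ for a folded function $A_\sigma$ that depends
only on $\bw_1,\dots,\bw_{i-1}$ and $\bp_i$.

Replace $h_j$ by $h_j+y$, where $y$ is uniform in $\bU_{j-1}\subseteq\bV_j$. This
does not change the distribution. Fix $h_j$ and $\bp_j$, and put
$B_\sigma(\cdot)=A_{\sigma\cup\{j\}}(h_j+\cdot)$ for $\sigma\subseteq[j-1]$. The
result is an expression of the form~\eqref{eq:E} with $\ell=j-1$. By
Lemma~\ref{lem:lower} and the identity $m=\Lambda^jt^j$,
\[
\Gamma\le2^{-\Omega(m)}+j\,2^{-\Omega(m/\Lambda^{j-2})}
\le2^{-\Omega(\Lambda^2t^j)}\le2^{-2^jt^j}
\]
for large $N$. This proves~\eqref{eq:bias} and Theorem~\ref{thm:pcp}.

\paragraph{Combining everything.}
We finish with a sampled FGLSS reduction~\cite{FGLSS96,Zuc96}. As
in~\cite{BCLNN}, we take the union bound over proofs, so the number of random
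bits of the verifier plays no role.

Fix $j\ge2$ with $j>1/\eps$, and let $P\le2^{t^{j+2}}$ be the proof length. A
\emph{test} consists of $t^j$ independent runs of the verifier, and it accepts if
all of them do. Each test is a conjunction of literals. Draw
$n=2^{(t^j-1)t^j}$ independent tests, and make them the vertices of a graph $G$.
Join two tests if no proof satisfies both. The tests satisfied by a given proof
form an independent set. Conversely, pairwise consistent conjunctions can be
satisfied simultaneously, so every independent set of size at least two is
satisfied by a single proof. The graph can be built in time quasi-polynomial in
$|\varphi|$.

If $\varphi$ is satisfiable, some proof passes a test with probability at least
$2^{-(jt+1)t^j}\ge2^{-t^{j+2}}$. So with high probability
$\alpha(G)\ge n\,2^{-t^{j+2}-1}$.

If $\varphi$ is unsatisfiable, each proof passes a test with probability at most
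$1/n$. It therefore passes $K$ of the $n$ tests with probability at most
$\binom nKn^{-K}\le1/K!$. Take $K=P+10$ and a union bound over the $2^P$ proofs.
With probability at least $0.99$ we get $\alpha(G)<K\le2^{t^{j+2}+1}$.

An $n/2^{3t^{j+2}}$-approximation distinguishes the two cases. Finally,
$\log n\ge t^{2j}/2$ and $j\eps>1$, so $3t^{j+2}\le(\log n)^{1/2+\eps}$ for large
$t$. A quasi-polynomial-time algorithm with ratio $n/2^{(\log n)^{1/2+\eps}}$
would thus decide \SAT{} in randomized quasi-polynomial time. This proves
Theorem~\ref{thm:hard}.\qed

\section{Further Research}

Corollary~\ref{cor:poly} and Theorem~\ref{thm:hard} determine the polynomial-time
approximability of \MIS{} as $n/2^{(\log n)^{1/2+o(1)}}$, but they leave the
$o(1)$ term open. It is also open whether Theorem~\ref{thm:main} can be improved
when $r$ is a large constant. A matching lower bound in that range seems to need
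a version of Theorem~\ref{thm:pcp} of nearly linear size. For \COL, our reduction
gives no lower bound, and the hardness exponent remains $3/4+\eps$~\cite{KP06}.

Our algorithms are randomized. Trying all choices in Step~3 of
Figure~\ref{fig:alg} makes Lemma~\ref{lem:key} deterministic, at a cost of
$n^{O(T)}$ time. This achieves the ratio of Corollary~\ref{cor:poly} for \MIS{}
in time $n^{O(\sqrt{\log n})}$. Can the same ratio be achieved deterministically
in polynomial time?

\end{document}
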